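\documentclass[10pt,leqno,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\del}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Ccal}{\mathcal C}

\title{Asymptotic velocities of large solutions of wave-Klein-Gordon systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a wide class of relativistic Klein-Gordon and wave-Klein-Gordon systems, we prove that the energy of a bounded global solution, regarded as a measure in the variable $x/t$, converges as $t\to\infty$. No smallness, symmetry or integrability is assumed. It follows that the solution disperses away from at most countably many rays, and that every localized structure which persists has an asymptotic velocity. The result covers the focusing Klein-Gordon equation, the $\phi^4$ model, the quadratic wave-Klein-Gordon model in $3+1$ dimensions, and strong couplings in divergence form in $2+1$ dimensions. The proof rests on an entropy inequality for the mollified energy density. We also apply it to arbitrarily large perturbations of a totally geodesic wave map from $\RR^{2+1}$ to hyperbolic space, where it gives one of the two components of the velocity.
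\end{abstract}

\section{Introduction}
\subsection{Objective and main results}

The global theory of wave-Klein-Gordon systems is mostly a theory of small solutions; see \cite{LM,IP} in three spatial dimensions, \cite{Ma,DM,DW} in two, and \cite{Zhao} in one. In particular, Duan and Ma \cite{DM} showed that in $\RR^{2+1}$ a strong coupling, that is, a pure Klein-Gordon quadratic term in the wave equation, is harmless for small data when it is in divergence form. They deduced the stability of the totally geodesic wave maps considered in \cite{AC}.

For large data the Klein-Gordon component need not decay, because solitary waves may exist. One expects the solution to split into radiation and localized objects which travel at constant velocities. The objective of this article is to prove the kinematic part of this picture for data of any size.

We write $\Box=\del_t^2-\Delta=-\del^\alpha\del_\alpha$ and $\phi=(u,v)$, where $u$ is the wave component and $v$ the Klein-Gordon component. We consider two types of systems:
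\begin{subequations}
\begin{equation}\label{sys-a}
\Box u+\nabla_uU(u,v)=0,\qquad \Box v+\nabla_vU(u,v)=0;
\end{equation}
\begin{equation}\label{sys-b}
\Box u=\del^\alpha\big(a_k(v)\del_\alpha v^k\big),\qquad
\Box v^k+\del_kU(v)=-\Omega_{kl}(v)J^\alpha\del_\alpha v^l .
\end{equation}
\end{subequations}

System \eqref{sys-a} is posed in dimension $d\in\{1,2,3\}$. Both components may be vector valued, and $u$ is absent unless $d=3$. The potential is $U=\frac12\sum_kc_k^2|v^k|^2+V$, with $c_k>0$ and $V\in C^2$. We assume that for some $r\geq1$, with $r<4$ if $d=3$,
\begin{equation}\label{growth}
|V|+|v||\nabla_vV|+|\phi||\nabla_uV|\leq C|v|^2\big(|\phi|+|\phi|^r\big).
\end{equation}
The potential need not be positive. We only ask for a $C^2$ function $\Phi(\phi)$ and constants $c>0$, $\kappa<\frac12$ such that
\begin{equation}\label{sign}
\|\nabla^2\Phi\|_{\rm op}\leq\kappa,\qquad
|\Phi|\leq C\big(|v|^2+(|u|-c)_+^2\big),\qquad
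U-\nabla\Phi\cdot\nabla U\geq c|v|^2 .
\end{equation}
Here are three examples.
\begin{itemize}
\item Any potential satisfying \eqref{growth} and $U\geq c|v|^2$, with $\Phi=0$.
\item The focusing equation $\Box v+v=|v|^rv$, with $\Phi=|v|^2/(2r+4)$.
\item The quadratic model $\Box u=|v|^2$, $\Box v+v=2uv$ in $\RR^{3+1}$. Take $\Phi=\frac15|v|^2+\Phi_1(u)$, where $\Phi_1=0$ for $u\leq\frac18$, $0\leq\Phi_1''\leq\frac15$, and $\Phi_1''=\frac15$ for $u\geq\frac14$. Then $U-\nabla\Phi\cdot\nabla U=\big(\frac1{10}(1-2u)+\Phi_1'\big)|v|^2\geq\frac1{20}|v|^2$.
\end{itemize}

System \eqref{sys-b} is posed in dimension $d=2$, with $u$ scalar. The functions $a_k$ and $U$ are smooth and vanish at $0$, $U\geq c|v|^2$, and
\[
J_\alpha=\del_\alpha u+a_k(v)\del_\alpha v^k,\qquad \Omega_{kl}=\del_ka_l-\del_la_k .
\]
It is a Lorentz invariant Lagrangian system with a strong coupling in divergence form.

The energy density is $e=\frac12|\del\phi|^2+U$ for \eqref{sys-a} and $e=\frac12|J|^2+\frac12|\del v|^2+U$ for \eqref{sys-b}, the norms being Euclidean. The local size of a solution is measured by
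\[
\varrho=|\del u|^2+|\del v|^2+|v|^2,\qquad
\Ecal(t,x)=\int_t^{t+1}\!\!\int_{|z-x|\leq1}\varrho(s,z)\,dz\,ds .
\]

\begin{theorem}\label{thm-main}
Let $\phi$ be a $C^2$ solution on $[0,\infty)\times\RR^d$ in one of the following situations:
\begin{itemize}
\item[(a)] $\phi$ solves \eqref{sys-a}, $\sup_t\|\varrho(t)\|_{L^1}<\infty$, $u(0)\in L^2$ and $\del_tu(0)\in L^1$;
\item[(b)] $\phi$ solves \eqref{sys-b}, its data are compactly supported, and $\sup_t\|v(t)\|_{C^\gamma(\RR^2)}<\infty$ for some $\gamma\in(0,1)$.
\end{itemize}
Then there is a nonnegative measure $\mu$ on the closed unit ball, of total mass $\int e\,dx$, with the following properties.
\begin{itemize}
\item[(i)] For every $g\in C_c(\RR^d)$,
\[
\lim_{t\to\infty}\int g(x/t)\,e(t,x)\,dx=\int g\,d\mu .
\]
\item[(ii)] There is a constant $C$ such that, whenever $t_j\to\infty$ and $x_j/t_j\to y$,
\[
\limsup_{j\to\infty}\Ecal(t_j,x_j)\leq C\mu(\{y\}).
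\]
If $|x_j|/t_j\to\infty$, then $\Ecal(t_j,x_j)\to0$.
\item[(iii)] If $x(t)$ is continuous and $\liminf_{t\to\infty}\Ecal(t,x(t))>0$, then $x(t)/t$ converges to an atom of $\mu$.
\end{itemize}
\end{theorem}

Thus for each $\delta>0$ there are finitely many velocities $y_1,\dots,y_N$ such that, for large $t$, the set $\{\Ecal(t,\cdot)\geq\delta\}$ lies within distance $o(t)$ of the points $ty_1,\dots,ty_N$.

The bound on $\varrho$ in (a) is often automatic. It holds for every finite energy solution when $U\geq c|v|^2$, for every solution which is small in the energy space, and for every global finite energy solution of $\Box v+v=v^3$ in $\RR^{3+1}$ \cite{Caz}. The H\"older bound in (b) is an assumption.

The method also applies to potentials with several vacua.

\begin{theorem}\label{thm-kink}
Let $U\in C^3(\RR^n)$ be nonnegative, with $\nabla^2U>0$ at each of its zeros. Let $v$ be a bounded $C^2$ solution of finite energy of $\Box v+\nabla U(v)=0$ on $[0,\infty)\times\RR$. Then assertion {\rm(i)} holds for a measure $\mu$ on $[-1,1]$. If $x(t)$ is continuous and $\liminf_{t\to\infty}U(v(t,x(t)))>0$, then $x(t)/t$ converges to a limit in $(-1,1)$.
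\end{theorem}

In the $\phi^4$ model, for instance, every kink which survives forever has an asymptotic velocity, whatever the initial data.

Our last result, Theorem \ref{thm-wm}, concerns the totally geodesic map $(t,x)\mapsto\gamma(x^1)$ from $\RR^{2+1}$ onto a geodesic of $\HH^n$. Its small perturbations were treated in \cite{DM,DW}. We consider smooth compactly supported perturbations of any size, with no a priori assumption. We prove that the distribution of their energy in the variable $x^2/t$ converges.

Let us compare these statements with what is known for large data. Soliton resolution has been proved for the sine-Gordon equation by inverse scattering \cite{CLL}, and for radial damped Klein-Gordon equations \cite{BRS}. For the energy critical wave equation it holds in the radial case, beginning with \cite{DKM}, and along a sequence of times without symmetry \cite{DJKM}. For undamped non-integrable Klein-Gordon equations, the dynamics is understood near particular solitons or at energies close to the ground state; see for example \cite{NS,KMM}. Decompositions into a free wave and a remainder were obtained by Soffer and Wu \cite{SW} for Klein-Gordon equations. Tao \cite{Tao07} obtained one for Schr\"odinger equations in dimension $d\geq5$, with a remainder localized near finitely many points whose motion is not determined. In the linear $N$-body problem, the existence of the asymptotic velocity is a basic step towards asymptotic completeness \cite{Graf,Der}. As far as we know, no counterpart was available for general large solutions of the equations above.

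We do not prove soliton resolution. We do not identify what is carried by the atoms of $\mu$, nor do we show that the rest is a free wave. The Klein-Gordon-Zakharov system is not covered, because its energy flux differs from its momentum density.

\subsection{Main difficulty and strategy of proof}

Take $d=1$ for this discussion. Let $e,p,\tau$ be the densities of energy, momentum and stress, and let $y=x/t$. For a convex function $f$ one has
\begin{equation}\label{intro-virial}
\frac{d}{dt}\int\big((f-yf')e+f'p\big)dx=\frac1t\int f''(y)\,q\,dx,\qquad q=\tau-2yp+y^2e .
\end{equation}
Multipliers of this kind go back to Morawetz \cite{Mor} and Nakanishi \cite{Nak}, and the use of convexity is as in \cite{Graf,Der}. If $q$ were nonnegative, the integral on the left would converge and the theorem would follow. Up to a divergence,
\[
q=|\del_x\phi+y\del_t\phi|^2-(1-y^2)W,
\]
where $W$ is at least cubic. For a dispersing solution $W$ is negligible. Inside a solitary wave it has size one forever, and it balances the first term on average. The difficulty is to prove this balance with an error integrable against $dt/t$, without knowing the number, the shape or the position of the solitary waves.

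We let the energy density locate them. Let $h$ be the Gaussian average of $e$ at a scale $R\ll t$, plus a small constant. Differentiating the entropy $h\log h$ twice, we obtain
\[
\iint q\,\psi\geq\iint q\,\psi\,b_R-\text{small error}
\]
for slowly varying $\psi\geq0$. Here $b_R\geq0$ is an explicit weight, which is close to zero near an isolated concentration of energy. A monotonicity formula in $R$ gives
\[
\int b_R(t,x)^2\,\frac{dR}R\leq C\log\Big(2+\frac1M\Big),
\]
where $M$ is the energy near $x$. About $\log t$ dyadic scales are available, and $W$ lives where $M$ is not too small. Averaging in $R$ therefore reduces the contribution of $W$ by a factor $(\log t)^{-1/2}$. The new test function is again nonnegative and slowly varying, so the step can be repeated at smaller scales. Three steps give $(\log t)^{-3/2}$, which is integrable against $dt/t$.

The divergence left aside above contains $u\,\del u$, so we also need $\|u\|_{L^2}$ to grow more slowly than $t$. This is automatic when $d=3$. When $d=2$ it comes from the divergence form of the coupling, the structure singled out in \cite{DM}.

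Section \ref{sec-tools} collects the classical tools. In Section \ref{sec-aux} we state a theorem on divergence-free tensors, which is proved in Section \ref{sec-proof}. Theorems \ref{thm-main} and \ref{thm-kink} are deduced in Section \ref{sec-appl}. Sections \ref{sec-wm} and \ref{sec-wm-proof} are devoted to wave maps.

\section{Some technical tools}\label{sec-tools}

\subsection{The energy-momentum tensor}

Greek indices run from $0$ to $d$ and are raised with $\eta=\mathrm{diag}(-1,1,\dots,1)$. Both systems have a symmetric divergence-free tensor
\begin{equation}\label{stress}
T^{\alpha\beta}=K^{\alpha\beta}-\eta^{\alpha\beta}\Lcal,\qquad
\Lcal=\tfrac12\eta_{\alpha\beta}K^{\alpha\beta}+U,\qquad T^{00}=e .
\end{equation}
Here $K^{\alpha\beta}=\del^\alpha\phi\cdot\del^\beta\phi$ for \eqref{sys-a}, and $K^{\alpha\beta}=J^\alpha J^\beta+\del^\alpha v\cdot\del^\beta v$ for \eqref{sys-b}. In both cases $K$ is a nonnegative matrix.

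\paragraph*{Equipartition.}
Multiplying the equations by $u$ and $v$, one finds
\begin{equation}\label{equi}
\Lcal=\del_\alpha\Xi^\alpha+W .
\end{equation}
For \eqref{sys-a},
\begin{equation}\label{equi-a}
\Xi^\alpha=\tfrac12\phi\cdot\del^\alpha\phi,\qquad W=V-\tfrac12\phi\cdot\nabla V .
\end{equation}
For \eqref{sys-b}, whose first equation reads $\del_\alpha J^\alpha=0$,
\begin{equation}\label{equi-b}
\Xi^\alpha=\tfrac12\big(uJ^\alpha+v\cdot\del^\alpha v\big),\qquad
W=U-\tfrac12v\cdot\nabla U+\tfrac12\big(a_l-v^k\Omega_{kl}\big)J^\alpha\del_\alpha v^l .
\end{equation}
By \eqref{stress} and \eqref{equi}, every covector $\xi$ satisfies
\begin{equation}\label{lower}
T^{\alpha\beta}\xi_\alpha\xi_\beta\geq-\eta(\xi,\xi)\,\del_\alpha\Xi^\alpha-|\xi|^2|W| .
\end{equation}

\paragraph*{Virial identity.}
Suppose that $e,p,\tau$ are bounded in $L^1(\RR)$ and that $\del_te+\del_xp=\del_tp+\del_x\tau=0$. Let $f''\in C_c^\infty(\RR)$ and $F=tf(x/t)$. The gradient of $F$ is bounded. Its Hessian is $t^{-1}f''(y)\,\xi\otimes\xi$, with $y=x/t$ and $\xi=(-y,1)$. Hence
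\begin{equation}\label{virial}
I_f(t):=\int(e\,\del_tF+p\,\del_xF)\,dx\ \text{ is bounded,}\qquad
I_f'(t)=\frac1t\int f''(y)\,q\,dx,
\end{equation}
with $q$ as in \eqref{intro-virial}.

\subsection{$L^2$ bounds on the wave component}

\begin{lemma}\label{lem-L2}
Suppose that $\nabla u(t)$ is bounded in $L^2(\RR^d)$ for $t\geq0$.
\begin{itemize}
\item[(a)] Let $d=3$, $u(0)\in L^2$, $\del_tu(0)\in L^1$, and let $\Box u$ be bounded in $L^1$. Then $\|u(t)\|_{L^2}\leq C(1+t)^{2/3}$.
\item[(b)] Let $d=2$, $u(0),\del_tu(0)\in L^1$, and $\Box u=\del_\alpha F^\alpha$ with $F^\alpha\in C^1$ bounded in $L^1$. Then $\|u(t)\|_{L^2}\leq C(1+t)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The frequencies $|\zeta|\geq\delta$ contribute at most $C\delta^{-2}$ to $\|u\|_{L^2}^2$.

In case (a), Duhamel's formula gives $|\hat u(t,\zeta)|\leq|\hat u(0,\zeta)|+C(1+t)|\zeta|^{-1}$. The frequencies $|\zeta|\leq\delta$ then contribute at most $C+C(1+t)^2\delta$. Take $\delta=(1+t)^{-2/3}$.

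In case (b), we integrate the term $\del_tF^0$ by parts in Duhamel's formula and obtain $|\hat u(t,\zeta)|\leq C(1+t)$. The low frequencies contribute at most $C(1+t)^2\delta^2$. Take $\delta=(1+t)^{-1/2}$.
\end{proof}

\subsection{The Gaussian kernel}

On $\RR$, let $G_R(x)=(2\pi)^{-1/2}R^{-1}\exp(-x^2/2R^2)$. Then
\begin{equation}\label{gauss}
R\,\del_RG_R=R^2G_R'',\qquad R^2G_R'=-xG_R,\qquad |G_R^{(n)}|\leq C_nR^{-n}(1+|x|/R)^nG_R .
\end{equation}
If $h$ is the convolution of $G_R$ with a positive measure, then $h\exp(x^2/2R^2)$ is a superposition of exponentials. It is therefore log-convex, that is,
\begin{equation}\label{LY}
1+R^2\del_x^2\log h\geq0 .
\end{equation}
This is the simplest case of the Li-Yau inequality \cite{LY}.

\section{Reformulation in terms of a conserved tensor}\label{sec-aux}

\subsection{The auxiliary system}

We retain only a few properties of the equations. Let $S^{\alpha\beta}\in C([1,\infty);L^1(\RR^d))$ be symmetric, with
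\begin{equation}\label{H1}
\del_\alpha S^{\alpha\beta}=0,\qquad |S^{\alpha\beta}|\leq C_0S^{00}.
\end{equation}
The total energy $E=\int S^{00}dx$ is constant. Put
\begin{equation}\label{defLambda}
M(t,x)=\int_{|z-x|\leq\sqrt t}S^{00}(t,z)\,dz,\qquad
\Lambda(t,x)=\log\Big(2+\frac1{M(t,x)+t^{-1}}\Big).
\end{equation}
We say that $S$ is {\sl admissible} if it satisfies \eqref{H1} and there are a vector field $\Xi$ and a function $w\geq0$, with $\del_\alpha\Xi^\alpha$ integrable on bounded time slabs, such that
\begin{equation}\label{H2}
S^{\alpha\beta}\xi_\alpha\xi_\beta\geq-\eta(\xi,\xi)\,\del_\alpha\Xi^\alpha-|\xi|^2w\quad\text{for all }\xi\in\RR^{1+d},
\end{equation}
and, for all $t,T\geq1$,
\begin{equation}\label{H3}
\|\Xi(t)\|_{L^1}\leq C_0t^{2/3},\qquad \int_1^T\!\!\int w\,\Lambda^{3/2}\,dx\,dt\leq C_0T .
\end{equation}
The last condition requires no decay of $w$ in time. It only says that $w$ is small where the energy is dilute.

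\subsection{Main result on the auxiliary system}

\begin{theorem}\label{thm-aux}
If $S$ is admissible, there is a compactly supported measure $\nu\geq0$ of mass $E$ such that, for every bounded continuous $g$,
\[
\lim_{t\to\infty}\int g(x/t)S^{00}(t,x)\,dx=\int g\,d\nu .
\]
When $d=1$, also $\int g(x/t)S^{01}dx\to\int y\,g(y)\,d\nu(y)$.
\end{theorem}

\section{Proof of Theorem \ref{thm-aux}}\label{sec-proof}

\subsection{Reduction to one dimension}

Fix a unit vector $\omega$. Integrate $S^{00}$, $\omega_aS^{0a}$, $\omega_a\omega_bS^{ab}$, $\Xi^0$, $\omega_a\Xi^a$ and $w$ over the hyperplanes $\omega\cdot x=\text{const}$. This gives an admissible tensor on $[1,\infty)\times\RR$. Indeed, \eqref{H1} and \eqref{H2} are preserved, and $\Lambda$ can only decrease because a slab contains more energy than a ball inside it.

By the Cram\'er-Wold theorem, a family of measures of mass $E$ converges weakly as soon as all its one-dimensional projections do. So it suffices to treat $d=1$. We write
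\[
(e,p,\tau)=(S^{00},S^{01},S^{11}),\qquad y=x/t,\qquad \xi=(-y,1),\qquad q=S^{\alpha\beta}\xi_\alpha\xi_\beta .
\]

Fix $A\geq2$. Let $T$ be large and set
\[
\lambda=\log T,\qquad D_T=\{T/A\leq t\leq AT,\ |x|\leq AT\},\qquad
\|\psi\|_L=\max_{|I|\leq2}L^{|I|}\sup|\del^I\psi|,
\]
where $\del^I$ denotes derivatives in $(t,x)$. Constants $C$ may depend on $A$, $C_0$ and $E$.

\subsection{Construction of the weights}

For $1\leq R\leq T$, with all convolutions taken in $x$, define
\[
S_R=G_R*S,\qquad h=h_R=G_R*e+T^{-1},\qquad \ell=\log(Th),\qquad
b_R=G_R*\big(1+R^2\del_x^2\ell\big).
\]
Since $h=G_R*(e+T^{-1})$, inequality \eqref{LY} gives $b_R\geq0$.

\begin{lemma}[Regularity of the weights]\label{lem-reg}
One has $0\leq\ell\leq C\lambda$. If $1\leq|I|\leq4$ and $\del^I$ contains at most two time derivatives, then $|\del^I\ell|\leq C(\lambda/R)^{|I|}$. Consequently $\|b_R\|_R\leq C\lambda^4$.
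\end{lemma}

\begin{proof}
The first bound follows from $T^{-1}\leq h\leq E+1$. The conservation laws give
\begin{equation}\label{ht}
\del_th=-G_R'*p,\qquad \del_t^2h=G_R''*\tau .
\end{equation}
So $\del^Ih$ is, up to sign, the convolution of $G_R^{(n)}$ with $e$, $p$ or $\tau$, where $n=|I|$. We use \eqref{gauss} and \eqref{H1}, and split the convolution at distance $\lambda R$:
\[
|\del^Ih|\leq C(\lambda/R)^n\,G_R*e+CR^{-n}\exp(-\lambda^2/4)\leq C(\lambda/R)^nh .
\]
The chain rule gives the bounds on $\ell$, and these give the bound on $b_R$.
\end{proof}

The next lemma shows that $b_R$ is small, for most $R$, at any point where there is some energy.

\begin{lemma}[Monotonicity in the scale]\label{lem-mono}
For $(t,x)\in D_T$,
\[
\int_{T^{7/10}}^Tb_R(t,x)^2\,\frac{dR}R\leq C\Lambda(t,x).
\]
\end{lemma}

\begin{proof}
Fix $(t,x)$ and consider $N(R)=\big(G_R*\log(Rh_R)\big)(x)$. By \eqref{gauss}, $R\,\del_Rh=R^2\del_x^2h$. Moreover $h^{-1}\del_x^2h=\del_x^2\ell+(\del_x\ell)^2$. Therefore
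\[
RN'(R)=1+2R^2G_R*\del_x^2\ell+R^2G_R*(\del_x\ell)^2 .
\]
Let $\beta=R^2G_R*\del_x^2\ell=b_R-1$. An integration by parts and the Cauchy-Schwarz inequality give
\[
\beta^2=\Big(\int zG_R(z)\,\del_x\ell(x-z)\,dz\Big)^2\leq R^2G_R*(\del_x\ell)^2 .
\]
Hence
\begin{equation}\label{mono}
RN'(R)\geq1+2\beta+\beta^2=b_R^2 .
\end{equation}

It remains to bound $N$ at the two ends. Since $Th_T\leq E+1$, we have $N(T)\leq C$. At $R=T^{7/10}$, which exceeds $\sqrt t$,
\[
Rh_R(z)\geq\frac{M(t,x)+T^{-1}}{\sqrt{2\pi}}\exp\Big(-\frac{(|z-x|+R)^2}{2R^2}\Big).
\]
Thus $N(T^{7/10})\geq\log(M+T^{-1})-C\geq-C\Lambda$. Integrating \eqref{mono} proves the lemma.
\end{proof}

\subsection{The entropy inequality}

\begin{lemma}\label{lem-entropy}
Let $\psi\geq0$ be a $C^2$ function supported in $D_T$, and let $1\leq R\leq L\leq T$. Then
\[
\iint q\,\psi\,dx\,dt\geq\iint q\,\psi\,b_R\,dx\,dt-C\lambda^2\,T\,\frac RL\,\|\psi\|_L .
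\]
\end{lemma}

\begin{proof}
We may assume $\|\psi\|_L=1$. Put $\Psi_{\alpha\beta}=\psi\,\xi_\alpha\xi_\beta$, so that $\|\Psi_{\alpha\beta}\|_L\leq C$. Consider the entropy density
\[
\sigma=h\ell-(h-T^{-1}).
\]
As a function of $h$, its first derivative is $\ell$ and its second derivative is $1/h$. Also $0\leq\sigma\leq(h-T^{-1})\ell$, so $\|\sigma(t)\|_{L^1}\leq C\lambda$. By \eqref{ht},
\[
\sigma_{tt}+2y\sigma_{tx}+y^2\sigma_{xx}
=\frac{(h_t+yh_x)^2}h+\ell\,\xi_\alpha\xi_\beta\,\del_x^2S_R^{\alpha\beta}.
\]
We multiply by $\psi$, discard the nonnegative term, and move the derivatives from $\sigma$ to $\psi$, $y\psi$ and $y^2\psi$. This gives
\[
\iint S_R^{\alpha\beta}\,\del_x^2(\ell\,\Psi_{\alpha\beta})
=\iint\ell\,\Psi_{\alpha\beta}\,\del_x^2S_R^{\alpha\beta}\leq\frac{C\lambda T}{L^2}.
\]
By Lemma \ref{lem-reg}, $|\del_x^2(\ell\Psi)-\Psi\del_x^2\ell|\leq C\lambda/(RL)$. Since $\|S_R(t)\|_{L^1}\leq C$, we obtain
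\[
R^2\iint S_R^{\alpha\beta}\Psi_{\alpha\beta}\,\del_x^2\ell\leq C\lambda T\frac RL .
\]
Equivalently,
\begin{equation}\label{entropy}
\iint S_R^{\alpha\beta}\Psi_{\alpha\beta}\geq\iint S_R^{\alpha\beta}\Psi_{\alpha\beta}\big(1+R^2\del_x^2\ell\big)-C\lambda T\frac RL .
\end{equation}

Finally we transfer the convolution from $S$ to the other factor. For a bounded function $a$ one has $|G_R*(\Psi a)-\Psi\,G_R*a|\leq C(R/L)\sup|a|$, hence
\[
\Big|\iint S_R^{\alpha\beta}\Psi_{\alpha\beta}\,a-\iint q\,\psi\,G_R*a\Big|\leq CT\frac RL\sup|a| .
\]
Apply this to the two sides of \eqref{entropy}, with $a=1$ and with $a=1+R^2\del_x^2\ell=O(\lambda^2)$.
\end{proof}

\subsection{Positivity of the averaged stress}

\begin{proposition}\label{prop-pos}
If $\psi\geq0$ is $C^2$, supported in $D_T$, and $\|\psi\|_T\leq1$, then
\[
\frac1T\iint q\,\psi\,dx\,dt\geq-\frac C{(\log T)^{3/2}} .
\]
\end{proposition}

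\begin{proof}
Let $L_j=T^{1-j/10}$ for $j=0,1,2,3$. For $j=1,2,3$ define
\[
B_j=\frac{20}\lambda\int_{L_j}^{T^{1/20}L_j}b_R\,\frac{dR}R .
\]
This is an average of the $b_R$ with respect to a probability measure. By Lemma \ref{lem-reg}, Lemma \ref{lem-mono} and the Cauchy-Schwarz inequality,
\begin{equation}\label{Bj}
\|B_j\|_{L_j}\leq C\lambda^4,\qquad 0\leq B_j\leq C(\Lambda/\lambda)^{1/2}\quad\text{in }D_T .
\end{equation}

Put $\psi_0=\psi$ and $\psi_j=\psi_{j-1}B_j$. Then $\psi_j\geq0$ and $\|\psi_j\|_{L_j}\leq C\lambda^{4j}$. We apply Lemma \ref{lem-entropy} to $\psi_{j-1}$ with $L=L_{j-1}$, and average over the scales $R$ which enter $B_j$. These satisfy $R/L_{j-1}\leq T^{-1/20}$. After the three steps,
\[
\iint q\,\psi\geq\iint q\,\psi_3-C\lambda^{10}T^{19/20}.
\]

Now we use \eqref{H2}:
\[
\iint q\,\psi_3\geq\iint\Xi^\alpha\del_\alpha\big((1-y^2)\psi_3\big)-C\iint w\,\psi_3 .
\]
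By \eqref{H3}, the first integral on the right is at most $C\lambda^{12}T^{5/3}L_3^{-1}=C\lambda^{12}T^{29/30}$ in absolute value. By \eqref{Bj} and \eqref{H3},
\[
\iint w\,\psi_3\leq C\lambda^{-3/2}\iint_{D_T}w\,\Lambda^{3/2}\leq C\lambda^{-3/2}T .
\]
This proves the proposition.
\end{proof}

\subsection{Conclusion of the proof}

Let $f$ be convex with $f''\in C_c^\infty(\RR)$, and let $0\leq\theta\in C_c^\infty(0,\infty)$. For large $T$ set $\bar I(T)=\int I_f(Ts)\theta(s)\,ds$. By \eqref{virial} and Proposition \ref{prop-pos}, with a suitable $A$,
\[
T\bar I'(T)=\frac1T\iint q\,f''(x/t)\,\theta(t/T)\,dx\,dt\geq-\frac{C_{f,\theta}}{(\log T)^{3/2}} .
\]
The function $\bar I$ is bounded and the negative part of its derivative is integrable. So $\bar I(T)$ converges.

Every $g\in C_c^\infty(\RR)$ is a difference of two such functions $f$, and every test function on $(0,\infty)$ is a difference of two such functions $\theta$. Since $I_g$ is bounded, the functions $s\mapsto I_g(Ts)$, extended by zero for $Ts<1$, converge weak-$*$ in $L^\infty(0,\infty)$. Let $m_g(t)=\int g(x/t)e\,dx$. Then $(tm_g)'=I_g$, and therefore
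\[
m_g(T)=\frac{m_g(1)}T+\int_{1/T}^1I_g(Ts)\,ds
\]
converges as $T\to\infty$.

Since $|p|\leq C_0e$, the energy in $\{|x|>C_0t+a\}$ is nonincreasing in $t$ for each $a>0$. Hence the energy in $\{|y|>C_0+1\}$ tends to zero. The first assertion of the theorem follows.

For the second, note that
\[
tm_g'=I_g-m_g=\int g'(y)(p-ye)\,dx .
\]
As a function of $\log t$, $m_g$ converges, and by \eqref{virial} its second derivative is bounded. So its first derivative tends to zero. On $[-C_0-1,C_0+1]$ the function $g'$ is an arbitrary smooth function. This completes the proof. \qed

\section{Application to the wave-Klein-Gordon systems}\label{sec-appl}

In Theorem \ref{thm-main}, (iii) follows from (ii). Indeed $x(t)/t$ is then bounded for large $t$, and its limit set is connected and contained in a finite set of atoms. So only (i) and (ii) have to be proved. We start with the two cases in which the tensor $T$ itself is admissible.

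\subsection{Strong couplings in divergence form: case (b) of Theorem \ref{thm-main}}

Since $v$ is bounded, $e$ is comparable to $\varrho$ and $|T^{\alpha\beta}|\leq Ce$. The energy flux has length at most $e$, so the solution is supported in $\{|x|\leq t+C\}$. The quantities $a_k(v)\del_\alpha v^k$ are bounded in $L^1$. Lemma \ref{lem-L2}(b) and \eqref{equi-b} then give $\|\Xi(t)\|_{L^1}\leq Ct^{1/2}$ for $t\geq1$.

By \eqref{equi-b}, $|W|\leq C|v|e$. The H\"older bound implies
\[
|v(t,x)|\leq C\|v(t)\|_{L^2(B(x,1))}^{\gamma/(1+\gamma)}\leq CM(t,x)^{\gamma/(2+2\gamma)} .
\]
Thus $|W|\Lambda^{3/2}\leq Ce$. In view of \eqref{lower}, $T$ is admissible with $w=|W|$. Theorem \ref{thm-aux} gives (i), and (ii) follows because $\varrho\leq Ce$. \qed

\subsection{Several vacua: proof of Theorem \ref{thm-kink}}

Again $|T^{\alpha\beta}|\leq e$. A compact set containing the range of $v$ contains only finitely many zeros of $U$. Choose a smooth map $Y$ such that $Y(v)=v-v_*$ near each such zero $v_*$. Then \eqref{equi} holds with
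\[
\Xi^\alpha=\tfrac12Y\cdot\del^\alpha v,\qquad
W=\tfrac12\big(\del^\alpha v-\nabla Y\,\del^\alpha v\big)\cdot\del_\alpha v+U-\tfrac12Y\cdot\nabla U .
\]
On the range of $v$ one has $|Y|+|\nabla U|\leq CU^{1/2}$ and $|W|\leq CU^{1/2}e$. In particular $|\Xi|+|\del_xU(v)|\leq Ce$, which gives
\begin{equation}\label{Usup}
U(v(t,x))\leq C\int_{|z-x|\leq1}e(t,z)\,dz\leq CM(t,x).
\end{equation}
So $|W|\Lambda^{3/2}\leq Ce$ and $T$ is admissible. This proves (i), and $\mu$ is supported in $[-1,1]$ because $|p|\leq e$. By \eqref{Usup} and connectedness, $x(t)/t$ converges to an atom of $\mu$.

It remains to exclude the limits $\pm1$. The solution is uniformly H\"older continuous in $x$, so the integral of $U(v)$ over $\{|z-x(t)|\leq1\}$ stays away from zero. On the other hand $U\leq e\mp p$. For continuous bounded $g\geq0$, Theorem \ref{thm-aux} gives
\[
\limsup_{t\to\infty}\int g(x/t)U(v)\,dx\leq\int(1\mp y)g(y)\,d\mu .
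\]
The right-hand side is arbitrarily small when $g$ is a narrow cutoff around $\pm1$. \qed

\subsection{Potentials without sign: case (a) of Theorem \ref{thm-main}}

Here $e$ may be negative. We first mollify $T$ at a fixed large scale.

\paragraph*{Local bounds.}
By Sobolev's inequality $\phi(t)$ is bounded in $L^6$, so the set $\{|u(t)|>c\}$ has bounded measure. Divide $\RR^d$ into equal cubes $Q$ whose volume is at least twice this bound. The norms $\|\phi(t)\|_{H^1(Q)}$ are bounded. Poincar\'e's inequality gives $\int_Q(|u|-c)_+^2\leq C\int_Q|\nabla u|^2$.

For $1\leq s\leq r$, the inequalities of H\"older and Gagliardo-Nirenberg give, with some $\theta\in(0,1]$,
\[
\int_Q|v|^2|\phi|^s\leq\|v\|_{L^6(Q)}^2\|\phi\|_{L^{3s/2}(Q)}^s\leq C\|\phi\|_{L^2(Q)}^\theta\int_Q\varrho .
\]
Here we used $3r/2<6$ when $d=3$. Thus \eqref{growth} and \eqref{sign} imply
\begin{equation}\label{local}
\int_Q\big(|T|+|\Phi|+|\nabla_uV|\big)\leq C\int_Q\varrho,\qquad
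\int_Q|W|\leq C\|\phi\|_{L^2(Q)}^\theta\int_Q\varrho .
\end{equation}
In particular Lemma \ref{lem-L2}(a) applies when $u$ is present, and
\begin{equation}\label{Xi-a}
\|\phi(t)\|_{L^2}+\|\Xi(t)\|_{L^1}\leq C(1+t)^{2/3}.
\end{equation}

For a cell $\Ccal=[i,i+1]\times Q$, let $\varrho_\Ccal$ and $W_\Ccal$ be the integrals of $\varrho$ and $|W|$ over $\Ccal$. On $[i,i+1]$ we have
\[
\|\phi(t)\|_{L^2(Q)}\leq n_\Ccal:=\|\phi(i)\|_{L^2(Q)}+\varrho_\Ccal^{1/2},
\]
and $\sum_Qn_\Ccal^6\leq C$. Hence, uniformly in $i$ and omitting the cells with $\varrho_\Ccal=0$,
\begin{equation}\label{cells}
\sum_QW_\Ccal\,\varrho_\Ccal^{-\theta/6}\leq C\sum_Qn_\Ccal^\theta\,\varrho_\Ccal^{1-\theta/6}\leq C .
\end{equation}

Finally, $\del^\alpha\del_\alpha\Phi(\phi)=\nabla^2\Phi(\del^\alpha\phi,\del_\alpha\phi)+\nabla\Phi\cdot\nabla U$. By \eqref{sign} there is $c_1>0$ such that
\begin{equation}\label{coercive}
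e\geq2c_1\varrho+\del^\alpha\del_\alpha\Phi(\phi).
\end{equation}

\paragraph*{Construction of an admissible tensor.}
Extend $T$ to $t<0$ by
\[
T^{ab}=0,\qquad T^{0a}(t)=T^{0a}(0),\qquad T^{00}(t)=T^{00}(0)-t\,\del_aT^{0a}(0).
\]
The extension is divergence-free on $\RR^{1+d}$. Let $k$ be the multiple of $\exp(-\langle\vep t\rangle-\langle\vep x\rangle)$ with integral one, where $\langle z\rangle=(1+|z|^2)^{1/2}$ and $0<\vep\leq1$. Then $|\del^2k|\leq C\vep^2k$. On each cube $Q$, every translate of $k$ varies by a factor bounded independently of $\vep$.

For a function $F$ on $\{t\geq0\}$, write $\tilde F$ for the space-time convolution of $k$ with the extension of $F$ by zero. Put
\[
\chi(x)=\int\exp(-\vep|x-z|)\,(\varrho+|\phi|^2)(0,z)\,dz,\qquad \chi_t(x)=\exp(-\vep t)\,\chi(x).
\]
Then $\chi\in L^1$. For $t\geq0$, the contribution of negative times to $k*T$ is $O_\vep(\chi_t)$. So are the boundary terms produced by moving derivatives from $\Phi$ or $\Xi$ to $k$.

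By \eqref{local}, $|\tilde T|\leq C\tilde\varrho$ and $|\del^\alpha\del_\alpha\tilde\Phi|\leq C\vep^2\tilde\varrho$. We fix $\vep$ so small that the last bound is at most $c_1\tilde\varrho$. Then \eqref{coercive} gives, for $t\geq0$,
\begin{equation}\label{smoothed}
k*T^{00}\geq c_1\tilde\varrho-C\chi_t,\qquad |k*T|\leq C(\tilde\varrho+\chi_t).
\end{equation}
We now add a static density and set
\[
S^{\alpha\beta}=k*T^{\alpha\beta}+C_1\chi\,\delta^\alpha_0\delta^\beta_0 .
\]
For $C_1$ large, $S^{00}\geq c_1\tilde\varrho+\chi$, so \eqref{H1} holds. By \eqref{lower}, condition \eqref{H2} holds with $\tilde\Xi$ and $w=\widetilde{|W|}+C\chi_t$. The first bound in \eqref{H3} follows from \eqref{Xi-a}.

We check the second bound. The term $\chi_t$ is harmless because $\Lambda\leq\log(2+t)$. Suppose that $(t,x)$ is at distance $D$ from a cell $\Ccal$. Then $S^{00}\geq c_1\tilde\varrho$ gives $M(t,x)\geq C^{-1}\exp(-CD)\varrho_\Ccal$, and therefore
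\[
\Lambda(t,x)^{3/2}\leq C(1+D)^{3/2}\varrho_\Ccal^{-\theta/6}.
\]
The contribution of $\Ccal$ to $w(t,x)$ is at most $C\exp(-\vep D)W_\Ccal$. Integrating in $x$ and summing over the cells with \eqref{cells}, we get $\int w\Lambda^{3/2}dx\leq C$ for all $t\geq1$. So $S$ is admissible.

\paragraph*{Conclusion.}
Let $\nu$ be given by Theorem \ref{thm-aux}, and let $\mu=\nu-C_1\|\chi\|_{L^1}\delta_0$. For bounded continuous $g$,
\begin{equation}\label{conv-smooth}
\int g(x/t)\,(k*T^{00})(t,x)\,dx\longrightarrow\int g\,d\mu .
\end{equation}
Taking $g=1$ shows that $\mu$ has mass $\int e\,dx$. For $g\in C_c^\infty$ and $s\leq t$, conservation of energy gives
\[
\Big|\int g\Big(\frac{x+z}t\Big)e(t-s,x)\,dx-\int g\Big(\frac xt\Big)e(t,x)\,dx\Big|\leq C\,\frac{|s|+|z|}t .
\]
We integrate against $k(s,z)$. The region $s>t$ contributes an exponentially small amount. So \eqref{conv-smooth} implies (i), first for smooth $g$ and then by density.

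By \eqref{smoothed} and \eqref{conv-smooth}, every bounded continuous $g\geq0$ satisfies
\[
c_1\limsup_{t\to\infty}\int g(x/t)\,\tilde\varrho(t,x)\,dx\leq\int g\,d\mu .
\]
Thus $\mu\geq0$. Since $\Ecal(t,x)\leq C\int_{|z-x|\leq1}\tilde\varrho(t,z)\,dz$, assertion (ii) follows as well.

It remains to locate the support of $\mu$. Let $\omega$ be a unit vector, $y=\omega\cdot x/t$, and $0\leq f''\in C_c^\infty(1,\infty)$. On the support of $f''(y)$ the covector $\xi=(-y,\omega)$ is timelike. Inequality \eqref{coercive} holds in every Lorentz frame, so on this support
\[
T^{\alpha\beta}\xi_\alpha\xi_\beta\geq C^{-1}\varrho+(y^2-1)\,\del^\alpha\del_\alpha\Phi(\phi).
\]
Insert this in \eqref{virial}, written for the projection of $T$ on $\omega$, and integrate in time. After two integrations by parts, the term containing $\Phi$ is bounded, because $\|\Phi\|_{L^1}\leq C$ and $\|\del\Phi\|_{L^1}\leq Ct^{2/3}$. Therefore
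\[
\int_1^\infty\!\!\int f''(y)\,\varrho\,dx\,\frac{dt}t<\infty .
\]
Together with (i) and \eqref{local}, this shows that $\mu$ vanishes on the half-space $\{z:\omega\cdot z>1\}$. As $\omega$ is arbitrary, $\mu$ is supported in the closed unit ball. \qed

\section{Large perturbations of a totally geodesic wave map}\label{sec-wm}

\subsection{Formulation of the problem}

Let $\gamma$ be a geodesic of $\HH^n$ parameterized by arc length. There are global coordinates $(u,v)\in\RR\times\RR^{n-1}$ in which $\gamma=\{v=0\}$ and the metric is
\[
(1+|v|^2)\,du^2+\mathsf h,\qquad \mathsf h=|dv|^2-\frac{(v\cdot dv)^2}{1+|v|^2} .
\]
Here $|v|=\sinh\rho$, where $\rho$ is the distance to $\gamma$. The totally geodesic map $\gamma(x^1)$ is $(u,v)=(x^1,0)$. For a general map $\varphi=(u,v)$ we write $u=x^1+\bar u$. The wave map equations are
\begin{equation}\label{wm}
\Box\bar u=\del^\alpha\big(|v|^2\del_\alpha u\big),\qquad
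D^\alpha\del_\alpha v=\tfrac12\,\mathrm{grad}_{\mathsf h}(|v|^2)\,\del^\alpha u\,\del_\alpha u,
\end{equation}
where $D$ is the covariant derivative of $\mathsf h$. Up to cubic terms this is
\[
\Box\bar u=\del_1|v|^2,\qquad \Box v+v=-2v\,\del_1\bar u,
\]
a system of the type studied in \cite{DM}. The energy density of the perturbation is
\[
e=\tfrac12|\del\bar u|^2+\tfrac12|v|^2|\del u|^2+\tfrac12|\del v|_{\mathsf h}^2 .
\]
The usual energy density of $\varphi$ is $e+\del_1\bar u+\frac12$. Note that $e$ vanishes identically only when $\varphi=\gamma(x^1+\text{const})$.

\subsection{Statement of the result}

\begin{theorem}\label{thm-wm}
Consider smooth initial data which agree with those of $\gamma(x^1)$ outside a compact set, and let $\varphi:[0,\infty)\times\RR^2\to\HH^n$ be the corresponding global wave map. There is a measure $\nu\geq0$ on $[-1,1]$, of mass $E=\int e\,dx$, such that for every continuous $g$
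\[
\lim_{t\to\infty}\int_{\RR^2}g(x^2/t)\,e(t,x)\,dx=\int g\,d\nu .
\]
In particular, for each $\delta>0$ there are at most $E/\delta$ numbers $y_j$ with the following property: as $t\to\infty$, every unit disc on which $\int e\,dx\geq\delta$ lies within distance $o(t)$ of one of the lines $x^2=y_jt$.
\end{theorem}

\begin{remark}
We obtain no statement on $x^1/t$. The background is invariant under boosts in $(t,x^2)$ but not in $(t,x^1)$. In the direction $x^1$, the energy flux and the momentum density of the perturbation differ by $|v|^2\del_t\bar u$.
\end{remark}

We use two known results. Let $\mathcal N\subset\RR^m$ be a closed hyperbolic manifold of dimension $n$, isometrically embedded, and let $\pi:\HH^n\to\mathcal N$ be the covering map. Consider smooth data on $\RR^2$ with values in $\mathcal N$ which are trivial outside a compact set.
\begin{itemize}
\item[(W1)] Such data give a global smooth wave map \cite{ST2}; see also \cite{KS,Tao09}.
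\item[(W2)] There is $\vep_0>0$ such that, if the energy is at most $\vep_0$, the Littlewood-Paley pieces of the solution satisfy $\|P_j\varphi\|_{L^6_tL^\infty_x}\leq C2^{-j/6}$. This is part of the small energy theory \cite{Tao01,Tat}, in the form stated in \cite{ST1}, where the solution space contains the Strichartz norms.
\end{itemize}
By finite speed of propagation and lifting, (W1) shows that the map in Theorem \ref{thm-wm} is global and smooth, with $(\bar u,v)$ supported in $\{|x|\leq t+C\}$.

\section{Proof of Theorem \ref{thm-wm}}\label{sec-wm-proof}

\subsection{The reduced tensor}

Let
\[
K_{\alpha\beta}=(1+|v|^2)\del_\alpha u\,\del_\beta u+\mathsf h(\del_\alpha v,\del_\beta v),\qquad
\Lcal=\tfrac12\del^\alpha\bar u\,\del_\alpha\bar u+\tfrac12|v|^2\del^\alpha u\,\del_\alpha u+\tfrac12\mathsf h(\del^\alpha v,\del_\alpha v).
\]
The energy-momentum tensor of $\varphi$ is $K^{\alpha\beta}-\eta^{\alpha\beta}(\Lcal+\del_1\bar u+\frac12)$. For $\alpha,\beta\in\{0,2\}$ put
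\[
S^{\alpha\beta}(t,x^2)=\int\big(K^{\alpha\beta}-\eta^{\alpha\beta}\Lcal\big)\,dx^1 .
\]
The functions $\bar u$, $K^{10}$ and $K^{12}$ have compact support at each time, so $S$ is divergence-free in $(t,x^2)$. Moreover $S^{00}=\int e\,dx^1$ and $|S^{\alpha\beta}|\leq CS^{00}$. By Theorem \ref{thm-aux}, it is enough to show that $S$ is admissible.

We will also use the local conservation law
\begin{equation}\label{flux}
\del_te=\sum_{a=1,2}\del_a\Big(\del_t\bar u\,\del_a\bar u+|v|^2\del_tu\,\del_au+\mathsf h(\del_tv,\del_av)\Big).
\end{equation}
The flux has length at most $e$.

\subsection{Direct bounds}

Since $\del_1u-\del_1\bar u=1$, we have pointwise
\[
\min(\rho,1)^2+|\del\rho|^2\leq Ce .
\]
So $(\rho-1)_+$ is supported on a set of bounded measure, and Poincar\'e's inequality shows that $\rho(t)$ is bounded in $H^1(\RR^2)$.

On a unit square $Q$ one has $\|\rho\|_{H^1(Q)}^2\leq C\int_Qe$. If $\int_Qe$ is small, this follows from Poincar\'e's inequality, because $\rho\leq1$ on half of $Q$. Otherwise it follows from the global bound. The Moser-Trudinger inequality bounds $\|\cosh\rho\|_{L^8(Q)}$, and $|v|\leq\rho\cosh\rho$. Hence
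\begin{equation}\label{v-local}
\int_Q\big(|v|^2+|v|^4\big)\leq C\int_Qe .
\end{equation}
In particular $|v|^2\del u$ is bounded in $L^1$. By the divergence form of \eqref{wm} and Lemma \ref{lem-L2}(b),
\begin{equation}\label{ubar}
\|\bar u(t)\|_{L^2}+\|\bar u(t)\|_{L^4}\leq C(1+t)^{1/2}.
\end{equation}

\subsection{Equipartition}

Let $Y=\zeta(v)v$, where $\zeta\in C_c^\infty$ equals $1$ near $0$, and set
\[
\Xi^\alpha=\tfrac12\bar u\big(\del^\alpha\bar u+|v|^2\del^\alpha u\big)+\tfrac12\mathsf h(Y,\del^\alpha v).
\]
By \eqref{v-local} and \eqref{ubar}, $\|\Xi(t)\|_{L^1}\leq C(1+t)^{1/2}$. The equations \eqref{wm} give $\Lcal=\del_\alpha\Xi^\alpha+W$, with
\[
W=\tfrac12\mathsf h\big(\del^\alpha v-D^\alpha Y,\del_\alpha v\big)
+\tfrac12(1-\zeta)|v|^2\del^\alpha u\,\del_\alpha u-\tfrac12|v|^2\del^\alpha u\,\del_\alpha\bar u .
\]
The covariant derivative of $Y$ is bounded and equals the identity at $v=0$. So the first two terms are bounded by $C\min(\rho,1)e$. The last one is bounded by $C|v|e$, and also by $C(e+|v|^2)$. Therefore
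\begin{equation}\label{W-wm}
|W|\leq C\min(\rho,1)\,(e+|v|^2).
\end{equation}
After integration in $x^1$, condition \eqref{H2} holds with $w=\int|W|\,dx^1$. Only the second bound in \eqref{H3} remains.

\subsection{Bound on $W$ and conclusion}

Consider a cell $\Ccal=[i,i+1]\times Q$, with $Q$ a square of the unit grid, and let $M_\Ccal=\int_{5Q}e(i,x)\,dx$. By \eqref{flux}, for $t\in[i,i+1]$,
\begin{equation}\label{persist}
\int_{3Q}e(t)\,dx\leq M_\Ccal\leq\int_{7Q}e(t)\,dx .
\end{equation}
We claim that
\begin{equation}\label{claim}
\iint_\Ccal|W|\,dx\,dt\leq CM_\Ccal^{17/16}.
\end{equation}
By \eqref{v-local} and \eqref{W-wm}, the left-hand side is at most
\[
CM_\Ccal\int_i^{i+1}\|\min(\rho,1)\|_{L^\infty(Q)}\,dt .
\]
This proves the claim when $M_\Ccal$ is bounded below by a fixed constant. So we may assume that $M_\Ccal$ is small.

Cover $\Ccal$ by a bounded number of cylinders $[t_0,t_0+r_0]\times B(x_0,r_0)$, with $[t_0,t_0+r_0]\subset[i,i+1]$, $x_0\in Q$, and $r_0$ small and fixed. At time $t_0$, the usual energy of $\varphi$ on $B(x_0,4r_0)$ is at most $C(r_0^2+M_\Ccal)$. Choose a circle of radius between $3r_0$ and $4r_0$ on which the squared $L^2$ norm of the angular derivative obeys the same bound. Outside this circle, interpolate to a constant in normal coordinates, then smooth and cut off the velocity. We obtain data of energy at most $C(r_0^2+M_\Ccal)\leq\vep_0$ which agree with those of $\varphi$ on $B(x_0,2r_0)$.

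Let $H(t)$ be the H\"older seminorm of order $1/7$ of $\pi\circ\varphi(t)$ on $B(x_0,r_0)$. We use finite speed of propagation, (W2) for the frequencies $2^j\geq1$, and Bernstein's inequality for the lower ones. This gives
\[
\int_{t_0}^{t_0+r_0}H(t)\,dt\leq C .
\]
The map $\pi$ is an isometry on balls of a fixed radius. So the same seminorm of $\min(\rho,1)$ is at most $CH(t)$. Interpolating with the $L^2$ bound,
\[
\|\min(\rho,1)\|_{L^\infty(B(x_0,r_0))}\leq C\big(1+H(t)\big)\|\min(\rho,1)\|_{L^2(3Q)}^{1/8}\leq C\big(1+H(t)\big)M_\Ccal^{1/16}.
\]
Integration in time proves \eqref{claim}.

For $i\geq16$ and $(t,x)\in\Ccal$, inequality \eqref{persist} gives $M(t,x^2)\geq M_\Ccal$, where $M$ is defined from $S$ by \eqref{defLambda}. Hence $\Lambda^{3/2}\leq CM_\Ccal^{-1/16}$ on $\Ccal$. This also holds for $1\leq i<16$, because $\Lambda$ is then bounded. Summing \eqref{claim} over $Q$, we get
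\[
\int_i^{i+1}\!\!\int w\,\Lambda^{3/2}\,dx^2\,dt\leq C\sum_QM_\Ccal\leq CE .
\]
So $S$ is admissible, and Theorem \ref{thm-aux} gives the measure $\nu$. It is supported in $[-1,1]$ by finite speed of propagation. Since $e\geq0$, the last assertion of Theorem \ref{thm-wm} holds with $y_j$ the atoms of $\nu$ of mass at least $\delta$. \qed

\end{document}
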